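\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Level structure, monodromy, and the Frey--Mazur conjecture in positive characteristic}
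\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11G10, 14F35, 14G17}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a curve of gonality at most $d$ over an algebraically closed field of characteristic $p>0$, and let $\ell\neq p$ be a prime. We show that if two abelian varieties of dimension at most $g$ over $K$, one of them without isotrivial factors, contain the same Galois module of large exponent prime to $p$, then their $\ell$-adic monodromy representations share a tensor factor. Here ``large'' depends only on $g,d,p,\ell$. If $A/K$ has big monodromy, then for every large prime $n$ the Galois module $A[n]$ is absolutely irreducible and determines $A$ up to isogeny. This proves the geometric Frey--Mazur conjecture for such abelian varieties, in all dimensions and with no hypothesis on reduction. The proof combines a Szpiro inequality with a normality theorem for the monodromy of a Zariski dense sequence of rational curves in a subvariety of $\mathscr{A}_g$.
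\end{abstract}

\maketitle

\section{Introduction}
This paper is about congruences between abelian varieties over function fields of positive characteristic. Kadets and Litt \cite{KL} proved that an abelian scheme over a fixed curve, whose monodromy is congruent to the trivial representation modulo a high power of $\ell$, is isotrivial up to isogeny. They asked for bounds depending only on the function field or on the gonality of the curve \cite[\S5.3]{KL}. The Frey--Mazur conjecture asks for more: there should be such a bound for congruences between \emph{any} two abelian varieties, modulo \emph{any} integer. We prove a bound of this kind in each dimension (Theorem \ref{main}), and deduce the conjecture for abelian varieties with big monodromy (Theorem \ref{FM}). The main tool is a statement about monodromy groups at a single prime $\ell$ (Theorem \ref{normality}), which turns out to control congruences at all primes other than $p$.

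\subsection{Main results}
Fix distinct primes $p$ and $\ell$. Let $k$ be an algebraically closed field of characteristic $p$, and let $K$ be the function field of a curve over $k$. For an abelian variety $A/K$, let $\g_A\subset\End(V_\ell A)$ be the Lie algebra of the image of $\Gal(K^{\rm sep}/K)$; it is semisimple. We call $A$ \emph{traceless} if no nonzero abelian subvariety of $A_{\bar K}$ is isogenous to one defined over $k$.

\begin{definition}
Abelian varieties $A,B$ over $K$ \emph{share a monodromy factor} if there are an ideal $\n\subset\g_{A\times B}$ and a nontrivial irreducible $\n$-module which occurs in both $V_\ell A$ and $V_\ell B$.
\end{definition}

This forces $\g_{A\times B}\neq\g_A\times\g_B$. Suppose that each irreducible constituent of $V_\ell A\oplus V_\ell B$ is acted on nontrivially by at most one simple ideal of $\g_{A\times B}$. Then the condition says exactly that $V_\ell A$ and $V_\ell B$ have a nontrivial irreducible $\g_{A\times B}$-submodule in common.

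\begin{theorem}\label{main}
For all $g,d$ there is a constant $N=N(g,d,p,\ell)$ with the following property. Suppose $K$ has gonality at most $d$, and let $A,B$ be abelian varieties over $K$ of dimension at most $g$, with $A$ traceless. If a finite Galois module of exponent $n>N$, $p\nmid n$, embeds in both $A(K^{\rm sep})$ and $B(K^{\rm sep})$, then $A$ and $B$ share a monodromy factor.
\end{theorem}

Say that $A$ has \emph{big monodromy} if $\g_A$ is simple and acts absolutely irreducibly on $V_\ell A$. This holds if $\g_A=\mathfrak{sp}_{2g}$, and in particular for all non-isotrivial elliptic curves.

\begin{theorem}\label{FM}
For all $g,d$ there is a constant $N=N(g,d,p,\ell)$ with the following property. Suppose $K$ has gonality at most $d$, let $A/K$ be an abelian variety of dimension $g$ with big monodromy, and let $n>N$ be a prime. Then
\begin{enumerate}
\item the Galois module $A[n]$ is absolutely irreducible, and
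\item every abelian variety $B/K$ with $B[n]\simeq A[n]$ is isogenous to $A$ over $K$.
\end{enumerate}
\end{theorem}

Taking $B$ in Theorem \ref{main} to be a constant elliptic curve gives the following special case.

\begin{corollary}\label{torsion}
If $A/K$ is traceless, the order of the prime-to-$p$ torsion subgroup of $A(K)$ is bounded in terms of $p$, $\dim A$ and the gonality of $K$.
\end{corollary}

\begin{remark}
When the monodromy representations are genuine tensor products, Theorem \ref{main} is weaker than what one expects: it produces a common tensor factor rather than a common constituent. See Question \ref{q-tensor}. Our constants are ineffective and, unlike that of \cite{KL}, they depend on the dimension.
\end{remark}

\subsection{Relation to previous work}
Over $\mathbb{C}$, Bakker and Tsimerman proved the Frey--Mazur conjecture for elliptic curves, uniformly in the gonality \cite{BT16}. They also treated abelian surfaces with quaternionic multiplication, uniformly in the genus \cite{BT13}. Sajadi \cite{Saj} recently proved the conjecture for semistable elliptic curves in any characteristic, with a bound depending on the genus and the characteristic. To our knowledge no uniform result of this type was known in higher dimension in characteristic $p$.

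The characteristic zero analogue of Corollary \ref{torsion} is a theorem of Looper and Yap \cite{LY}, made explicit by Gao and Gu \cite{GG}. For elliptic curves in characteristic $p$ see \cite{Poo}. The methods of \cite{LY,GG} work with rational points on the abelian variety. We work on its moduli space instead.

Several of our ingredients have antecedents. Theorem \ref{szpiro} is an analogue of Deligne's Arakelov inequality \cite{Del87}. The use of isogenies coming from Harder--Narasimhan filtrations is taken from R\"ossler \cite{Ros} and Yuan \cite{Yua}. On a fixed curve, boundedness of abelian schemes up to $p$-power isogeny is due to Bakker, Shankar and Tsimerman \cite{BST}. That raising the level produces sections vanishing to high order goes back to Nadel \cite{Nad} and Hwang--To \cite{HT}. Passing to a limit of monodromy groups, and using that inertia has few fixed points in the resulting tower, is an idea of Cadoret and Tamagawa \cite{CT}, who treat towers of curves. The translation between congruences and endomorphism rings is in the spirit of Masser--W\"ustholz \cite{MW} and R\'emond \cite{Rem}.

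\subsection{Outline of proof}
Suppose we have a sequence of counterexamples $(A_i,B_i)$ to Theorem \ref{main}. Glue $A_i$ to $B_i$ along their common submodule. By Weil restriction and Zarhin's trick we obtain rational curves in the moduli space of principally polarized abelian varieties of some fixed dimension. We may assume they form a generic sequence in a subvariety $S$. The idempotents separating $A_i$ from $B_i$ have unbounded denominators. So it is enough to show that they come from endomorphisms defined over all of $S$.

This follows from Tate's isogeny conjecture once we know that the monodromy Lie algebras of the curves contain a nonzero ideal of that of $S$. If they do not, the limit of their monodromy groups defines an infinite tower over $S$, and all but finitely many of the curves lift to any given level. By a Szpiro inequality, which holds after a $p$-power isogeny, each curve meets the boundary and the orbifold locus of $S$ a number of times proportional to its degree. The lifted curve must pass through sheets of the tower fixed by the local monodromy, and high in the tower these are a very small proportion of all sheets. A dimension count then gives a section of an ample line bundle vanishing to high order along them. It must vanish on almost all of the curves, which contradicts their density.

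\section{Notation and preliminaries}
\subsection{Notation}
Any sequence of algebraically closed fields of characteristic $p$ embeds in a single one. Extension of constants does not change Galois images or homomorphisms of abelian varieties. We therefore work over one field $k$, and fix a generator of $\prod_{r\neq p}\Z_r(1)$.

If $A$ is an abelian variety over a finitely generated extension $F/k$, we write $\Gamma_A\subset \GL(T_\ell A)$ for the image of the Galois group and $\g_A$ for its Lie algebra over $\Q_\ell$. We put $\End^0=\End\otimes\Q$. If $A$ is semistable over the function field of a smooth projective curve $C$, then $\Lie A$ is the Lie algebra of its N\'eron model, and $\omega_A=(\Lie A)^\vee$ is its Hodge bundle.

\subsection{Basic properties}
We use the following standard facts.
\begin{enumerate}
\item[(A1)] The algebra $\g_A$ is semisimple \cite[1.3.9, 3.4.13]{Del80}. If $\g_A=0$, then $A_{\bar F}$ is isogenous to a constant abelian variety, by the Lang--N\'eron theorem.
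\item[(A2)] Descend $F$ and $A$ to a finitely generated subfield of $k$. The resulting Galois image $\Gamma_A^{\rm ar}$ contains $\Gamma_A$ as a normal subgroup. An element of $\End(V_\ell A)$ centralized by an open subgroup of $\Gamma^{\rm ar}_A$ lies in $\End^0(A_{\bar F})\otimes\Q_\ell$. This is Tate's conjecture, proved by Zarhin and Mori; see \cite[XII]{MB}.
\item[(A3)] Suppose $\Gamma_A$ acts trivially modulo $\ell^2$ on some lattice. Then $\Gamma_A$ is a torsion-free pro-$\ell$ group contained in $\exp \g_A$. All endomorphisms of $A_{\bar F}$ are defined over $F$ \cite{Sil}. If $F=k(C)$, then $A$ is semistable \cite[IX]{SGA}.
\item[(A4)] For semistable $A/k(C)$ we have $\deg\omega_A=\deg\omega_{A^\vee}\geqslant0$, and the degree vanishes only if $A$ is isotrivial \cite[IX, XI]{MB}. It is unchanged by isogenies of degree prime to $p$. The variety $(A\times A^\vee)^4$ has a principal polarization over any field of definition of $A$ (Zarhin's trick).
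\item[(A5)] For semistable $A/k(C)$, subgroup schemes of height one correspond to subbundles $\h\subset\Lie A$ stable under the $p$-operation $\Fr^*\Lie A\to\Lie A$. For the quotient $A'$ there is an exact sequence \cite{Eke}
\[0\to\h\to\Lie A\to\Lie A'\to\Fr^*\h\to0.\]
Thus $\deg\omega_{A'}=\deg\omega_A-(p-1)\deg\h$.
\item[(A6)] For semistable and principally polarized $A/k(C)$, the de Rham cohomology $H^1_{\rm dR}(A)$ extends to a vector bundle $\mathscr{H}$ on $C$ with $\mathscr{H}/\omega_A\simeq\omega_A^\vee$. The Gauss--Manin connection on $\mathscr H$ has logarithmic poles at the points of bad reduction and is regular elsewhere \cite[III.9, VI]{FC}.
\item[(A7)] If $\mathscr{V}$ is a semistable bundle of rank $r$ and slope $\mu$ on a curve of genus $b$, the Harder--Narasimhan slopes of $\Fr^*\mathscr{V}$ are within $(r-1)\max(0,2b-2)$ of $p\mu$ \cite{Sun}.
\end{enumerate}

\begin{lemma}\label{schur}
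Suppose $V_\ell A$ and $V_\ell B$ are isomorphic and absolutely irreducible as $\g_{A\times B}$-modules. Then $A_{\bar K}$ and $B_{\bar K}$ are isogenous, and $\Hom(A_{\bar K},B_{\bar K})\simeq\Z$.
\end{lemma}
\begin{proof}
The $\g_{A\times B}$-linear maps $V_\ell A\to V_\ell B$ form a line, on which $\Gamma^{\rm ar}_{A\times B}$ acts by a character $\chi$. The determinants of $V_\ell A$ and $V_\ell B$ are the same power of the cyclotomic character, so $\chi$ has finite order. Now apply (A2).
\end{proof}

\section{A Szpiro inequality}
In this section we bound the height of an abelian variety over $k(t)$, after a $p$-power isogeny, by the ramification of its \emph{adjoint} representation. The distinction matters, because twisting can make the usual conductor large without changing the map to the moduli space.

\subsection{Some lemmas}\label{setup}
Let $A$ be an abelian variety of dimension $g$ over $k(t)$, and write $\Gamma=\Gamma_A$, $\g=\g_A$. Let $L=k(t)(A[\ell^2])$, and let $C\to\mathbb{P}^1$ be the corresponding Galois cover, with group $G$. Let $\tilde C\to\mathbb{P}^1$ be the pro-cover with group $\Gamma$. We set
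\[h(A)=\deg\omega_{A_L}.\]
The stabilizer $\Gamma_{\tilde x}$ of a point $\tilde x\in\tilde C(k)$ is an inertia group. If $\sigma\neq1$ lies in the stabilizer $G_x$ of $x\in C(k)$, put $i_x(\sigma)=v_x(\sigma^*\varpi-\varpi)$, where $\varpi$ is a uniformizer at $x$.

\begin{definition}
Let $\tilde x$ lie over $x$, and let $1\ne\gamma\in\Gamma_{\tilde x}$. If $\gamma$ has finite order, its image $\sigma\in G$ is nontrivial, and we put $i(\gamma)=i_x(\sigma)$. Otherwise we put $i(\gamma)=1$. Let $\delta_x$ be the maximum of $i(\gamma)$ over the $\gamma\in\Gamma_{\tilde x}$ which do not centralize $\g$, and let $\delta_x=0$ if there are none. Set
\[\delta(A)=\sum_{x\in C(k)}\delta_x .\]
\end{definition}

The curve $C$ and the number $\delta(A)$ do not change under $p$-power isogenies, or on replacing $A$ by $(A\times A^\vee)^4$. Since $\g$ is semisimple, its centralizer in $\Gamma$ is finite. Let $\Theta$ be the subgroup generated by the elements of inertia groups that centralize $\g$. It is finite and normal in $\Gamma$, and it injects into $G$.

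\begin{lemma}\label{rational}
The group $\Theta\subset\End(V_\ell A)$ is contained in $\End^0(A_L)$.
\end{lemma}
\begin{proof}
Let $\gamma\in\Gamma_{\tilde x}$ centralize $\g$. The centralizer of $\g$ in $\Gamma$ is finite and normalized by $\Gamma_A^{\rm ar}$. So $\gamma\in\End^0(A_L)\otimes\Q_\ell$ by (A2) and (A3).

Let $A_x$ be the identity component of the fibre at $x$ of the N\'eron model of $A_L$; it is a semiabelian variety. The group $G_x$ acts on $A_x$, and $\gamma$ acts on $V_\ell A_x\subset V_\ell A$ through one of these automorphisms. The maps
\[\End^0(A_L)\to\End^0(A_x),\qquad \End^0(A_x)\otimes\Q_\ell\to\End(V_\ell A_x)\]
are injective. Hence the image of $\gamma$ in $\End^0(A_x)\otimes\Q_\ell$ is rational, and therefore so is $\gamma$.
\end{proof}

\begin{lemma}\label{lower}
There is a constant $c_0=c_0(g,p)$ with the following property. Let $C\to C_1$ be a finite separable map to a smooth curve of genus $b$. Let $B_1$ be a semistable abelian variety of dimension $g$ over $k(C_1)$ with $s$ points of bad reduction, and let $B$ be its base change to $L=k(C)$. Put $\kappa=\max(0,2b-2+s)$.

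If $\deg\omega_{B_1}>c_0\kappa$, then there is a quasi-isogeny $B\to B'$ over $L$ with $\deg\omega_{B'}<\deg\omega_B$. Moreover, every automorphism of $B$ which is semilinear over a $k$-automorphism of $L$ (possibly the identity) induces an automorphism of $B'$.
\end{lemma}
\begin{proof}
We construct $B'$ functorially from a step in the Harder--Narasimhan filtration of $\Lie B_1$, $\Lie B_1^\vee$ or $\omega_{B_1}$. These filtrations commute with pullback to $C$, so the last assertion will be automatic.

Suppose first that the maximal destabilizing subbundle $\h\subset\Lie B_1$ has slope $\mu>g\kappa$. By (A7) the slopes of $\Fr^*\h$ are at least $p\mu-g\kappa>\mu$. So the $p$-operation vanishes on $\h$, and by (A5) the corresponding quotient has smaller degree. If the same happens for $B_1^\vee$, we take the quotient of $B_1^\vee$ and dualize.

We may thus assume that all slopes of $\omega_P^\vee$ are at most $g\kappa$, where $P=(B_1\times B_1^\vee)^4$. Set $\tau_0=g\kappa$ and $\tau_{j+1}=p\tau_j+g\kappa$. Then $g\tau_{2g+1}=c_0\kappa$ for a constant $c_0(g,p)$. The bundle $\omega_P$ has at most $2g$ distinct slopes, so for some $j\leqslant2g$ it has none in $(\tau_j,\tau_{j+1}]$. Let $\omega_P^+\subset\omega_P$ and $\omega^+\subset\omega_{B_1}$ be the parts of slope greater than $\tau_{j+1}$. By hypothesis $\omega^+\neq0$, so $\deg\omega^+>0$.

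Let $\mathscr{H}$ be the bundle of (A6) for $P$. The slopes of $\mathscr{H}/\omega_P^+$ are at most $\tau_j$. The connection and the Verschiebung induce $\mathscr O$-linear maps
\[\omega_P^+\to(\mathscr{H}/\omega_P^+)\otimes\Omega^1_{C_1}(\log),\qquad \omega^+\to\Fr^*(\omega_{B_1}/\omega^+).\]
The targets have slopes at most $\tau_{j+1}$, so both maps vanish. Thus the subspace $\omega^+_L\subset H^1_{\rm dR}(B/L)$ is horizontal and stable under Verschiebung. It is killed by Frobenius, as it consists of invariant forms.

Let $\mathbb{D}$ be the contravariant Dieudonn\'e module of $B[p^\infty]$ over a Cohen ring of $L$, so that $\mathbb{D}/p=H^1_{\rm dR}(B/L)$. Define $\mathbb{D}\subset\mathbb{D}'\subset p^{-1}\mathbb{D}$ by $p\mathbb{D}'/p\mathbb{D}=\omega_L^+$. Then $\mathbb{D}'$ is stable under the connection and Verschiebung, and Frobenius carries it into $\mathbb{D}$. Over a field with a finite $p$-basis, the Dieudonn\'e functor is an anti-equivalence from $p$-divisible groups to Dieudonn\'e crystals \cite[Main Theorem 1]{dJ}. Hence $\mathbb{D}\subset\mathbb{D}'$ comes from an isogeny $B'\to B$ whose kernel has height one.

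Let $\h\subset\Lie B'$ correspond to this kernel. The kernel of $\omega_B\to\omega_{B'}$ is the pullback $\omega_C^+$ of $\omega^+$ to $C$, since the two subbundles agree generically. By (A5) it is also $\Fr^*\h^\vee$. Therefore
\[\deg\omega_B-\deg\omega_{B'}=(1-1/p)\deg\omega^+_C>0.\qedhere\]
\end{proof}

\subsection{The inequality}
\begin{theorem}\label{szpiro}
There is a constant $c=c(g,p,\ell)$ such that every abelian variety $A/k(t)$ of dimension $g$ admits an isogeny $A\to A'$ over $k(t)$, of $p$-power degree, with $h(A')\leqslant c\,\delta(A')$.
\end{theorem}
\begin{proof}
Consider the abelian varieties $B/k(t)$, equipped with a quasi-isogeny from $A$, for which $\Theta\subset\End(B_L)$. They exist. Indeed, by Lemma \ref{rational} there is an integer $a>0$ with $a\Theta\subset\End(A_L)$. The subgroup scheme $\bigcap_{\theta\in\Theta}\ker(a\theta)$ is Galois stable, and we may take the quotient by it. Among all such $B$, choose one with $\deg\omega_{B_L}$ minimal.

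Let $C_1=C/\Theta$, with function field $L_1$. The Galois group of $L_1$ has image $\Theta\times\Gamma_{A_L}$ in $\Gamma$. Let $\chi$ be the projection to $\Theta$. Then $\gamma\mapsto\chi(\gamma)^{-1}$ is a cocycle of $\Gal(L/L_1)$ with values in $\operatorname{Aut}(B_L)$. The twist $B_1$ of $B_{L_1}$ by this cocycle has Galois image $\Gamma_{A_L}$, so it is semistable, and $(B_1)_L=B_L$.

If $\deg\omega_{B_1}>c_0\kappa$, then the variety $B'$ of Lemma \ref{lower} descends to $k(t)$ and carries an action of $\Theta$. This contradicts minimality. Hence
\[\deg\omega_{B_L}\leqslant c_0|\Theta|\max(0,2b-2+s),\]
where $b$ and $s$ refer to $C_1$ and $B_1$.

Over a point of bad reduction, inertia contains an element of infinite order, which cannot centralize $\g$. So $s\leqslant\delta(A)$. Subtracting the Hurwitz formulas for $C\to\mathbb{P}^1$ and $C\to C_1$ gives
\[|\Theta|(2b-2)=-2|G|+\sum_{x}\ \sum_{\sigma\in G_x\setminus\Theta}i_x(\sigma).\]
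No lift of $\sigma\in G_x\setminus\Theta$ to $\Gamma_{\tilde x}$ centralizes $\g$. If $i_x(\sigma)>1$, then $\sigma$ lifts to the wild inertia subgroup of $\Gamma_{\tilde x}$, which is finite. In all cases, then, $i_x(\sigma)\leqslant\delta_x$. We conclude that $\deg\omega_{B_L}\leqslant 2c_0|G|\,\delta(A)$, where $|G|\leqslant|\GL_{2g}(\Z/\ell^2)|$.

Finally, choose an isogeny $A\to B$ and let $A'$ be the quotient of $A$ by the $p$-primary part of its kernel. Then $h(A')=\deg\omega_{B_L}$ by (A4), and $\delta(A')=\delta(A)$.
\end{proof}

\section{Monodromy of dense sequences of rational curves}
We now compare the monodromy of a sequence of abelian varieties over $k(t)$ with that of its Zariski closure in moduli.

\subsection{Some lemmas}
The first lemma says that a sufficiently general curve in a cover cannot often meet a small proportion of the sheets over a fixed subscheme.

\begin{lemma}\label{volume}
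Let $S$ be an integral projective variety of dimension $r\geqslant1$, let $\mathscr{L}$ be an ample line bundle on $S$, let $T\subsetneq S$ be a closed subscheme, and let $\varepsilon>0$. There is $\theta>0$ with the following property.

Let $\pi:Y\to S$ be finite and surjective, with $Y$ integral, and let a finite group $Q$ act on $Y$ over $S$. Let $T'$ be an open and closed subscheme of $\pi^{-1}T$, such that each point lies in $qT'$ for at most $\theta|Q|$ elements $q\in Q$. Then there is a closed subset $Y_0\subsetneq Y$ such that
\[\deg f^{-1}(T')\leqslant\varepsilon\deg f^*\pi^*\mathscr{L}\]
for every map $f$ from a smooth projective connected curve to $Y$ whose image is not contained in $Y_0$.
\end{lemma}
\begin{proof}
We write line bundles additively and suppress pullbacks. Let $S'$ be the blow-up of $S$ along $T$, with exceptional divisor $E$. Choose $a>0$ so that $a\mathscr{L}$ is globally generated and $\mathscr{M}=a\mathscr{L}-E$ is ample on $S'$. Choose an integer $w\geqslant a/\varepsilon$, and then $\theta>0$ with
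\[r\,w(1+w)^{r-1}\,\theta\,(\mathscr{M}^{r-1}\cdot E)<(\mathscr{M}^r)\qquad\text{on }S'.\]

The blow-up $Y'$ of $Y$ along $\pi^{-1}T$ is integral and finite over $S'$. The preimage $E'\subset Y'$ of $T'$ is an effective Cartier divisor, open and closed in the preimage of $E$. Summing its translates under $Q$ shows that
\[(\mathscr{M}^{r-1}\cdot E')\leqslant\theta\deg(\pi)\,(\mathscr{M}^{r-1}\cdot E).\]
On $E'$, the bundle $-E'$ equals $\mathscr{M}-a\mathscr{L}$. This embeds in $\mathscr{M}|_{E'}$, because $a\mathscr{L}$ is globally generated. Hence
\begin{align*}
h^0(Y',m\mathscr{M}-wmE')&\geqslant h^0(Y',m\mathscr{M})-\sum_{j=0}^{wm-1}h^0(E',(m+j)\mathscr{M})\\
&\geqslant\frac{\deg(\pi)\,m^r}{r!}\Big((\mathscr{M}^r)-r\,w(1+w)^{r-1}\theta\,(\mathscr{M}^{r-1}\cdot E)\Big)+o(m^r),
\end{align*}
which is positive for large $m$. Choose a nonzero section, and let $Y_0$ be the union of $\pi^{-1}T$ and the image of its zero locus. A curve not contained in $Y_0$ lifts to $Y'$, and on it $w\deg E'\leqslant\deg\mathscr{M}\leqslant a\deg\mathscr{L}$.
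\end{proof}

\begin{lemma}\label{measure}
Let $M^+$ be a compact $\ell$-adic Lie group with Lie algebra $\m$, let $M$ be an open subgroup, and let $H$ be a closed subgroup. Suppose $\Lie H$ contains no nonzero ideal of $\m$. If $u\in M^+$ does not centralize $\m$, then $\{m\in M: mum^{-1}\in H\}$ has Haar measure zero.
\end{lemma}
\begin{proof}
This set is locally the zero locus of finitely many analytic functions. If it has positive measure, it therefore has an interior point. Replacing $u$ by a conjugate, we may assume it contains an open subgroup $M'$. Let $v$ be an $M'$-conjugate of $u$. The map $m\mapsto mvm^{-1}v^{-1}$ sends $M'$ into $H$, so $(1-\Ad v)\m\subset\Lie H$. The sum of these subspaces over all $v$ is nonzero and stable under $M'$. It is thus a nonzero ideal, a contradiction.
\end{proof}

Next we describe local monodromy in terms of the moduli space. Put $U=\Sp_{2g}(\Z_\ell)$, and let $U_n$ be its principal congruence subgroup of level $\ell^n$. Let $X$ be a smooth projective toroidal compactification, over $k$, of the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $\ell^2$ structure \cite[IV.6.7, V.5.8]{FC}. We choose it equivariant for $U/U_2$. After blowing up the boundary strata in order of increasing dimension, we may assume that the boundary $D=\sum D_j$ has simple normal crossings, and that distinct components in one $U$-orbit are disjoint.

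The determinant $\lambda$ of the Hodge bundle is pulled back from an ample bundle on the minimal compactification \cite[V.2.5]{FC}. So for any line bundle $\mathscr{N}$ on $X$, the bundle $\lambda^a\otimes\mathscr{N}^{-1}$ is generated by global sections over $X\setminus D$ for some $a$. This gives
\begin{equation}\label{degree}
\deg f^*\mathscr{N}\leqslant a\deg f^*\lambda\qquad\text{for every curve }f:C\to X\text{ not contained in }D.
\end{equation}

For $n\geqslant2$ let $X_n$ be the normalization of $X$ in the cover of level $\ell^n$. The group $U$ acts on $\tilde X=\varprojlim X_n$. The cover $\tilde X\to X$ has pro-$\ell$ Galois group $U_2$ and is \'etale away from $D$, so Abhyankar's lemma applies to it. If $\tilde z\in\tilde X(k)$ lies over $z$, its stabilizer $I(\tilde z)$ in $U_2$ is therefore topologically generated by commuting elements $u_j(\tilde z)$, one for each $D_j$ containing $z$. They are unipotent, and their formation is $U$-equivariant. The class of $u_j$ modulo $\ell^n$ is a locally constant function on the preimage of $D_j$ in $X_n$.

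\begin{definition}
A \emph{type} $\tau$ consists of an element $\sigma\in U/U_2$ and a rational number $a_j$ for each boundary component. We attach to it the closed subscheme
\[T_\tau=X^\sigma\cap\bigcap_{a_j\neq0}D_j.\]
For $\tilde z$ over $T_\tau$, choose a lift $\gamma\in U$ of $\sigma$ fixing $\tilde z$, let $\gamma_s$ be its semisimple part, and set
\[u_\tau(\tilde z)=\gamma_s\exp\Big(\sum_j a_j\log u_j(\tilde z)\Big)\in\GL_{2g}(\Q_\ell).\]
\end{definition}

\begin{lemma}\label{continuity}
The element $u_\tau(\tilde z)$ does not depend on $\gamma$, and $u_\tau(m\tilde z)=m\,u_\tau(\tilde z)m^{-1}$ for $m\in U_2$. For each $n$ there is $n'$ such that $u_\tau$ modulo $\ell^n\operatorname{Mat}_{2g}(\Z_\ell)$ is a locally constant function on the preimage of $T_\tau$ in $X_{n'}$.
\end{lemma}
\begin{proof}
Since $\sigma$ fixes $z$, it preserves each $D_j$ through $z$. So $\gamma$ commutes with the unipotent group $I(\tilde z)$. The possible $\gamma$ form a coset of $I(\tilde z)$, and hence all have the same semisimple part. Equivariance is clear.

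If $e$ is the order of $\sigma$, then $\gamma^e$ is unipotent, and $\gamma_s=\gamma\exp(-e^{-1}\log\gamma^e)$ is a fixed polynomial in $\gamma$ with rational coefficients. Likewise the second factor of $u_\tau$ is a fixed polynomial in the $u_j$. So for large $n'$, the class of $u_\tau$ modulo $\ell^n$ depends only on $\gamma$ and the $u_j$ modulo $\ell^{n'}$.

The preimage of $T_\tau$ in $X_{n'}$ is covered by the fixed loci of the finitely many lifts of $\sigma$ to $U/U_{n'}$. If such a lift fixes the image of $\tilde z$, it comes from an element of $U$ fixing $\tilde z$. Thus our function is well defined, and it is locally constant on each member of a finite closed cover. It is therefore locally constant.
\end{proof}

\subsection{The normality theorem}
A sequence of points of an integral variety is \emph{generic} if each proper closed subset contains only finitely many of its terms.

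\begin{theorem}\label{normality}
Let $Z_i$ be a sequence of principally polarized abelian varieties of dimension $g$ over $k(t)$, with Galois images $\Gamma_i$ and Lie algebras $\g_i\neq0$. Suppose that $h(Z_i)\leqslant c\,\delta(Z_i)$ for a constant $c$. After passing to a subsequence, there exist
\begin{enumerate}
\item a normal integral variety $S^\circ/k$ and an abelian scheme $\mathscr{Z}/S^\circ$ with full level $\ell^2$ structure, with rational Tate module $V$ and monodromy Lie algebra $\m\subset\End(V)$,
\item a generic sequence $\eta_i\in S^\circ(\overline{k(t)})$ with $\mathscr{Z}_{\eta_i}\simeq(Z_i)_{\overline{k(t)}}$, and
\item a nonzero ideal $\n\subset\m$,
\end{enumerate}
such that, when $V_\ell Z_i$ is identified with $V$ along a suitable path, $\n\subset\g_i\subset\m$ and $\Gamma_i$ normalizes $\n$.
\end{theorem}
\begin{proof}
\emph{Step 1: the variety and the limit group.} Let $C_i,\tilde C_i,G_i$ be as in \S\ref{setup}. A symplectic basis of $T_\ell Z_i$ gives an inclusion $\Gamma_i\subset U$ and equivariant maps $C_i\to X$ and $\tilde C_i\to\tilde X$. We have $h_i:=h(Z_i)=\deg\lambda|_{C_i}>0$. We may assume that $G_i\subset U/U_2$ is a fixed group $G$.

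Let $\bar S\subset X$ be minimal among the closed subsets containing infinitely many of the $C_i$, and discard the curves not contained in it. Then $\bar S$ is irreducible and $G$-stable, and the generic points $\eta_i$ of the $C_i$ form a generic sequence in it. Let $S$ be its normalization, and let $S^\circ$ be the part of $S$ over $X\setminus D$. Discarding finitely many terms, each $C_i$ lifts uniquely and $G$-equivariantly to $S$.

Fix a connected component of the $U_2$-torsor $S^\circ\times_X\tilde X$. Let $M\subset U_2$ be its stabilizer, which is the monodromy group of $\mathscr{Z}$. Let $M^+$ be its stabilizer in the preimage of $G$ in $U$, so that $M=M^+\cap U_2$. Normalizing $S$ in this component gives a tower of integral varieties $S_n\to X_n$, with limit $\tilde S$. After changing our bases by elements of $U_2$, each $\tilde C_i$ maps to $\tilde S$. Then $\Gamma_i\subset M^+$, and so $\g_i\subset\m$.

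By a diagonal argument we may assume that, for each $n$, the image of $\Gamma_i$ in $U/U_n$ is eventually constant. Let $H\subset M^+$ be the inverse limit of these eventual images. Let $\n$ be the largest ideal of $\m$ contained in $\Lie H$. It is normalized by $H$ and by $M$, and hence by $\Gamma_i\subset HM$.

\emph{Step 2: $\n\subset\g_i$ for large $i$.} Write $\m=\n\oplus\n'$ as a sum of ideals. Choose a basis $\xi_a$ of $\n$ consisting of logarithms of elements of $H\cap U_2$. Approximating these elements in $\Gamma_i$ gives $\xi_{a,i}\in\g_i$ with $\xi_{a,i}\to\xi_a$. Let $(c_{ab})$ be the inverse of the matrix of the Killing form of $\n$, and put
\[\Omega_i=\sum_{a,b} c_{ab}\ad\xi_{a,i}\ad\xi_{b,i}.\]
This operator preserves $\n$, $\n'$ and $\g_i$. It converges to the Casimir operator of $\n$, which is the identity on $\n$ and zero on $\n'$. For large $i$ it therefore has disjoint spectra on $\n$ and $\n'$. Then the projection onto $\n$ is a polynomial in $\Omega_i$, and so it preserves $\g_i$. The projections of the $\xi_{a,i}$ span $\n$ for large $i$, which proves the claim.

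It remains to show that $\n\neq0$. We assume $\n=0$ and prove that $\delta(Z_i)=o(h_i)$, contrary to the hypothesis.

\emph{Step 3: assigning types.} Let $x\in C_i(k)$ have $\delta_x>0$, and choose $\tilde x$ above it. We attach to $x$ a type $\tau$ such that:
\begin{itemize}
\item[$(*)$] the preimage of $T_\tau$ in $C_i$ has length at least $\delta_x$ at $x$, and $u_\tau(\tilde x)$ is an element of $\Gamma_i$ which does not centralize $\m$.
\end{itemize}

Suppose first that the maximum defining $\delta_x$ is attained by an element $\gamma$ of finite order, with image $\sigma\in G$. Take $\tau=(\sigma,0)$, so that $u_\tau(\tilde x)=\gamma$. The ideal of $X^\sigma$ is locally generated by functions $\sigma^*f-f$, and these vanish on $C_i$ to order at least $i_x(\sigma)=\delta_x$. So $(*)$ holds.

Otherwise $\delta_x=1$ and the wild inertia centralizes $\g_i$. Let $\gamma\in\Gamma_{\tilde x}$ come from a lift of our fixed generator of tame inertia. It does not centralize $\g_i$. Let $\sigma$ be its image in $G$, let $e=|G_x|$, and let $m_j$ be the intersection multiplicity of $C_i$ with $D_j$ at $x$. The $\ell$-adic tame character of $k(t)$ restricts to $e$ times that of $k(C_i)$ at $x$. Hence $\gamma^e=\prod_j u_j(\tilde x)^{m_j}$. For $\tau=(\sigma,(m_j/e)_j)$ we thus have $u_\tau(\tilde x)=\gamma$, and $(*)$ holds again.

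Let $R>0$. By \eqref{degree} applied to $\mathscr{O}(D)$, the points of the second kind with $\sum m_j>R$ contribute at most $ah_i/R$ to $\delta(Z_i)$, where $a$ is independent of $R$ and $i$. The types of all other points lie in a finite set depending only on $R$. So it suffices to show, for each fixed type $\tau$, that
\begin{equation}\label{goal}
\sum_{x\in C_i\text{ of type }\tau}\delta_x=o(h_i).
\end{equation}

\emph{Step 4: proof of \eqref{goal}.} Consider a connected component of the preimage of $T_\tau$ in $S$. The group $M$ is transitive on the fibres of $\tilde S\to S$. By Lemma \ref{continuity} and compactness, the values of $u_\tau$ at the points of $\tilde S$ over this component therefore form a single orbit under conjugation by $M$. Let $T$ be the union, with its scheme structure, of those components for which this orbit lies in $M^+$ and does not centralize $\m$. By $(*)$, all points of type $\tau$ map to $T$.

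We have $T\neq S$. Otherwise $u_\tau$ would be constant on $\tilde S$, as each $S_n$ is connected, and would then commute with $M$.

Let $\varepsilon>0$, let $\mathscr{L}$ be an ample bundle on $X$, and take $\theta$ from Lemma \ref{volume} for $(S,\mathscr{L},T,\varepsilon)$. We have $H=\bigcap_n HU_n$. So by Lemma \ref{measure} there is $n$ such that, for each of the finitely many orbits just considered, the proportion of the orbit lying in $HU_n$ is at most $\theta$. Take $n'$ from Lemma \ref{continuity}. The condition $u_\tau\in HU_n$ defines an open and closed subscheme $T'$ of the preimage of $T$ in $Y=S_{n'}$. Lemma \ref{volume} applies to it, with $Q=M/(M\cap U_{n'})$.

Let $C_i'=\tilde C_i/(\Gamma_i\cap U_{n'})$. This is a finite cover of $C_i$ which maps to $Y$. For large $i$ we have $\Gamma_i\subset HU_n$, and by genericity $C'_i$ does not map into $Y_0$. By $(*)$, every point of $C_i'$ over a point of type $\tau$ then maps to $T'$. Dividing the inequality of Lemma \ref{volume} by $\deg(C'_i/C_i)$, we find
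\[\sum_{x\text{ of type }\tau}\delta_x\leqslant\varepsilon\deg\mathscr{L}|_{C_i}.\]
By \eqref{degree} we have $\deg\mathscr{L}|_{C_i}=O(h_i)$. As $\varepsilon$ was arbitrary, this proves \eqref{goal}.
\end{proof}

\section{Main theorems}
\subsection{Congruences}\label{construction}
Both proofs use the following construction. A function of minimal degree on a curve is separable. So if $K$ has gonality at most $d$, it is a separable extension of $k(t)$ of degree at most $d$. Given an abelian variety $P/K$, apply Theorem \ref{szpiro} to $R=\operatorname{Res}_{K/k(t)}P$ to obtain $R\to R'$, and set
\[Z(P)=(R'\times R'^\vee)^4.\]
This is principally polarized over $k(t)$, and $h(Z(P))\leqslant 8c\,\delta(Z(P))$. Over $\bar K$, the variety $R$ is the product of the conjugates of $P$. Hence $P$ is a direct factor of $Z(P)$ over $\bar K$, up to $p$-power isogeny. If $P_i$ is a sequence with $\g_{P_i}\neq0$, of bounded dimension and over fields of bounded gonality, then Theorem \ref{normality} applies to a subsequence of the $Z_i=Z(P_i)$.

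In that situation we write $\mathscr{E}=\End^0(\mathscr{Z}/S^\circ)$, and $\mathscr{E}_i$ for the geometric endomorphism algebra of $Z_i$. By (A3) and the normality of $S^\circ$, the algebra $\mathscr{E}$ is the endomorphism algebra of the geometric generic fibre. Restriction to $\eta_i$ gives inclusions $\mathscr{E}\subset\mathscr{E}_i\subset\End(V)$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose there are counterexamples $(K_i,A_i,B_i)$, with common submodules $W_i$ whose exponents tend to infinity.

We first reduce to the case where $A_i$ and $B_i$ are geometrically simple. By (A3), after an extension of bounded degree all of their endomorphisms are defined over $K_i$. Suppose $0\neq A'\subsetneq A_i$ is an abelian subvariety, and put $W'=W_i\cap A'$. Then $W'$ embeds in both $A'$ and $B_i$, while $W_i/W'$ embeds in both $A_i/A'$ and $B_i/W'$. One of these two modules has exponent at least the square root of that of $W_i$. We treat subvarieties of $B_i$ in the same way, and the process stops after at most $2g$ steps. If isogeny factors of $A_i$ and $B_i$ share a monodromy factor, then so do $A_i$ and $B_i$. Hence we still have counterexamples, and by (A1) we have $\g_{A_i}\neq0$.

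Let $P_i=(A_i\times B_i)/W_i$, with $W_i$ embedded antidiagonally. Apply Theorem \ref{normality} to $Z_i=Z(P_i)$. Let $A_i'$ and $B_i'$ be the images of $A_i$ and $B_i$ in $Z_i$ over $\bar K_i$. They are simple, and $A_i'\cap B_i'$ contains a copy of $W_i$.

The algebra $\g_i$ acts faithfully on the span of the $\Gamma_i$-translates of $V_\ell A'_i+V_\ell B'_i$. Since $\Gamma_i$ normalizes $\n\neq0$, the ideal $\n$ acts nontrivially on $V_\ell A_i'$ or on $V_\ell B_i'$. But $A_i$ and $B_i$ share no monodromy factor. So there is a projector $\epsilon$ onto an isotypic component of the $\n$-module $V$ which vanishes on exactly one of $V_\ell A_i'$ and $V_\ell B_i'$.

There are finitely many isotypic projectors for ideals of $\m$, and the arithmetic Galois group of the generic fibre of $\mathscr{Z}$ permutes them. Hence $\epsilon\in\mathscr{E}\otimes\Q_\ell$ by (A2). On the other hand, $\epsilon$ lies in the associative algebra generated by $\n\subset\g_i$, so it commutes with $\mathscr{E}_i$. Therefore $\epsilon\in F_i\otimes\Q_\ell$, where $F_i$ is the intersection of $\mathscr{E}$ with the centre of $\mathscr{E}_i$.

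The algebra $F_i$ is a product of number fields. It acts on each simple abelian subvariety of $Z_i$ through one of its factors $F$, and $F\otimes\Q_\ell$ acts faithfully on the rational Tate module of that subvariety. By the choice of $\epsilon$, the factors attached to $A_i'$ and $B_i'$ are different. So some idempotent $f_i\in F_i$ is the identity on $A_i'$ and zero on $B_i'$.

Now $f_i$ is a central idempotent of the fixed algebra $\mathscr{E}$, and there are only finitely many of these. Choose $m>0$ so that all of them become endomorphisms of $\mathscr{Z}$ after multiplication by $m$. Then $mf_i$ is multiplication by $m$ on $A_i'$ and zero on $B_i'$. So $m$ kills $W_i$ for every $i$, a contradiction.
\end{proof}

\subsection{Big monodromy}
For Theorem \ref{FM} we must spread out all of $\mathscr{E}_i$ to $S^\circ$. We use the familiar principle that a pure local system with no nonzero slopes has finite monodromy; compare \cite{Kos}.

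\begin{lemma}\label{rigid}
In the situation of Theorem \ref{normality}, let $\mathscr{C}\subset\End(V)$ be the commutant of $\n$. If $\mathscr{E}_i\otimes\Q_\ell=\mathscr{C}$ for all $i$, then $\mathscr{E}_i=\mathscr{E}$ for all $i$.
\end{lemma}
\begin{proof}
Descend $S^\circ$ and $\mathscr{Z}$ to a finitely generated subfield of $k$, large enough that the arithmetic Galois group normalizes $\n$. Spreading out, we get an abelian scheme over a smooth connected $\F_p$-variety $S_0$, from which $\mathscr{Z}$ is pulled back over a dense open subset of $S^\circ$. Shrinking $S_0$, we may assume the Newton polygon is constant. Then $\mathscr{C}$ is a lisse subsheaf of $\End(V)$ on $S_0$. By (A2) it suffices to show that $\mathscr{C}$ has finite monodromy.

Fix an isomorphism $\iota:\overline{\Q}_\ell\simeq\overline{\Q}_p$. It defines the slopes of Frobenius on a lisse sheaf at each closed point. We claim that the slopes of $\mathscr{C}$ are constant. Any two closed points lie in the image of a smooth connected curve, so we may check this on such a curve. There, every lisse sheaf has the same Frobenius polynomials as some overconvergent $F$-isocrystal \cite{Abe}. By Grothendieck's specialization theorem \cite{Kat}, the sum of the squares of the slopes at a closed point is then at most its generic value. Equality holds exactly when the slopes are the generic ones, as they are at almost all points. The sums for $\mathscr{C}$ and for $\End(V)/\mathscr{C}$ add up to a constant, which proves the claim.

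For large $i$, the point $\eta_i$ maps to a point of $S_0$. Let $w$ be a closed point in its closure. Endomorphisms specialize, so the stalk of $\mathscr{C}$ at $w$ is spanned by endomorphisms of an abelian variety over $\overline{\F}_p$. A power of Frobenius acts trivially on it. Hence all slopes of $\mathscr{C}$ vanish, at every closed point and for every $\iota$.

The Frobenius eigenvalues on $\mathscr{C}$ are ratios of Frobenius eigenvalues of abelian varieties of fixed dimension. So they are algebraic numbers of bounded degree, they have complex absolute values $1$, and they are units away from $p$. We have just seen that they are units at $p$ as well. They are therefore roots of unity of bounded order. Frobenius acts semisimply on the Tate module of an abelian variety. By the Chebotarev density theorem, the monodromy group of $\mathscr{C}$ is thus a compact $\ell$-adic Lie group of finite exponent, and so it is finite.
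\end{proof}

\begin{proof}[Proof of Theorem \ref{FM}]
(1) Suppose $A_i[n_i]$ is not absolutely irreducible, for primes $n_i\to\infty$. Then either it is reducible or it has a non-scalar endomorphism. In both cases $A_i[n_i]^2=A_i[n_i]\otimes\F_{n_i}^2$ has a Galois submodule $W_i$ which is not of the form $A_i[n_i]\otimes\Lambda$ for a subspace $\Lambda\subset\F_{n_i}^2$. Put $P_i=A_i\times(A_i^2/W_i)$, and apply Theorem \ref{normality} to $Z_i=Z(P_i)$.

Geometrically, $Z_i$ is isogenous to a product of conjugates of $A_i$. Each of these has simple monodromy Lie algebra, so $\Gamma_i$ permutes the simple ideals of $\g_i$ transitively. Hence $\n=\g_i$. By Lemma \ref{schur}, the commutant of $\g_i$ is $\mathscr{E}_i\otimes\Q_\ell$. Lemma \ref{rigid} now shows that $\mathscr{E}_i=\mathscr{E}$.

The fixed order $\End(\mathscr{Z})$ is maximal at almost all primes. So for large $i$ the geometric endomorphism ring of $Z_i$ is maximal at $n=n_i$. The same then holds for the direct factor $P_i$, that is,
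\[\End(P_i)\otimes\Z_n\simeq\operatorname{Mat}_3(\Z_n).\]
The projection onto $A_i$ is an idempotent of rank one in this ring. By Morita equivalence,
\[T_n(A_i^2/W_i)=T_nA_i\otimes\tilde\Lambda,\qquad\text{where }\tilde\Lambda=\Hom(A_i,A_i^2/W_i)\otimes\Z_n\supset\Z_n^2.\]
Thus $W_i=T_nA_i\otimes(\tilde\Lambda/\Z_n^2)$, contrary to its choice.

(2) Take $N\geqslant p$ so large that Theorem \ref{main} holds for gonality $d$ and part (1) holds for gonality $2d$. The variety $A$ is traceless and $\dim B=g$, so $A$ and $B$ share a monodromy factor. The corresponding ideal $\n\subset\g_{A\times B}$ surjects onto the simple algebra $\g_A$. Hence $V_\ell A$ is an absolutely irreducible $\n$-module, and $V_\ell B$ is isomorphic to it. The complementary ideal acts on both by scalars, and therefore by zero.

By Lemma \ref{schur}, $\Hom(A_{\bar K},B_{\bar K})$ is generated by an isogeny $\phi$. The Galois group acts on $\phi$ through a character $\chi$ of order at most $2$. By (1), $A[n]$ remains absolutely irreducible over the field cut out by $\chi$. As $\phi$ is not divisible by $n$, its restriction to $A[n]$ is a nonzero multiple of the given isomorphism $A[n]\simeq B[n]$. That isomorphism is defined over $K$, so $\chi$ is trivial.
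\end{proof}

\section{Remarks and extensions}
\subsection{Tensor products}
One should not expect an isogeny in the conclusion of Theorem \ref{main} in general. Already over $\mathbb{C}$ there are non-rigid traceless abelian schemes \cite{Fal}, which deform without changing their monodromy. The natural statement concerns Tate modules.

\begin{question}\label{q-tensor}
In Theorem \ref{main}, can one conclude that $V_\ell A$ and $V_\ell B$ have an irreducible $\g_{A\times B}$-submodule in common?
\end{question}

Our theorem leaves open only the case of constituents $V_0\otimes V_1$ and $V_0\otimes V_2$, where $V_0$ is nontrivial and $V_1\not\simeq V_2$. If $V_1$ and $V_2$ have ramification negligible compared to the height, the proof of Theorem \ref{normality} does not see them.

\subsection{Other questions}
The constant in Lemma \ref{lower} grows with both $p$ and $g$, and the passage to a Zariski closure takes place in a fixed moduli space. We do not know whether either dependence is necessary for full level structures.

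\begin{question}
Can the constants in Theorems \ref{main} and \ref{FM} be taken independent of $p$? Is there a bound, depending only on $p$ and the gonality of $K$, for the integers $n$ prime to $p$ such that some nonzero traceless abelian variety over $K$ has full level $n$ structure?
\end{question}

A positive answer to the second question would combine the uniformity in the curve proved here with the uniformity in the dimension proved in \cite{KL}.

\end{document}
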